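\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\lk}{\preccurlyeq}
\newcommand{\gk}{\succcurlyeq}
\newcommand{\vk}{\varkappa}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Blow-up for the averaged Euler equations]
{Finite time blow-up of smooth solutions of the averaged Euler equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the averaged Euler (or Euler-$\alpha$) equations
$$
\begin{array}{c}
\dot v+\nabla_uv-\alpha^2[\nabla u]^t\cdot\triangle u=-\operatorname{grad}p,\\
v=(1-\alpha^2\triangle)u,\quad \operatorname{div}u=0,
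\end{array}
$$
can become singular in finite time. This holds without forcing, for every $\alpha>0$, in every smooth bounded domain of $\R^3$ with the no-slip condition, and also on $\R^3$ and $\mathbb T^3$. Consequently the right invariant $H^1$ metric on the volume preserving diffeomorphism group is geodesically incomplete in dimension three. The proof builds an infinite nested sequence of hyperbolic flows. Each of them winds a very weak vortex tube into a coil, and this coil drives the next, faster, flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\Omega$ be a compact domain in $\R^3$ with smooth boundary. The averaged Euler equations of Holm, Marsden and Ratiu \cite{HMR}, which also govern an inviscid fluid of second grade, are
\begin{equation}\label{ea}
\begin{array}{c}
\partial_t(1-\alpha^2\triangle)u+\nabla_u(1-\alpha^2\triangle)u-\alpha^2[\nabla u]^t\cdot\triangle u=-\operatorname{grad}p,\\
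\operatorname{div}u=0,\quad u=0\text{ on }\partial\Omega,\quad u(0)=u_0 .
\end{array}
\end{equation}
Following the approach of Arnold \cite{A} and Ebin and Marsden \cite{EM} to perfect fluids, Marsden, Ratiu and Shkoller \cite{MRS} identified \eqref{ea} with the geodesic flow of a right invariant $H^1$ metric. The group is $\mathcal D^s_{\mu,0}$, the volume preserving $H^s$ diffeomorphisms that fix $\partial\Omega$ pointwise. They proved local existence and uniqueness for $s>5/2$.

The potential vorticity $\curl(1-\alpha^2\triangle)u$ is carried by a velocity that is three derivatives smoother, and one would like to know whether this prevents singularities. Solutions are global in two dimensions \cite{S} and for axisymmetric flow without swirl \cite{JNTX}. They are also global when a fourth order viscosity is added \cite{MS}. For \eqref{ea} itself, Hou and Li \cite{HL} found a continuation criterion, but global regularity has remained open; see \cite{BN}.

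For the Euler equations, $\alpha=0$, blow-up from smooth data was recently obtained by OpenAI \cite{O} and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}; see also \cite{Z}. These works develop the layer cascades of C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng \cite{CMZ}, and they amplify short waves exponentially. For $\alpha>0$ there is a further obstacle. On small scales, $\alpha^2\nabla u$ has the size of the circulation of $(1-\alpha^2\triangle)u$ around a circle, and Kelvin's theorem conserves circulation. A singularity must therefore gather unbounded circulation, out of smooth data, in finite time.

\subsection{Main Results}

\begin{thm}\label{main}
Let $\alpha>0$, and let $\Omega$ be a smooth compact domain in $\R^3$, or $\R^3$, or $\mathbb T^3$. There are a smooth divergence-free field $u_0$, vanishing on $\partial\Omega$, and a finite time $t_*>0$ such that the solution of \eqref{ea} is smooth on $[0,t_*)\times\Omega$ and
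$$\lim_{t\uparrow t_*}\|\nabla u(t)\|_{L^\infty}=\infty .$$
The field $\curl(1-\alpha^2\triangle)u_0$ can be supported in any given interior ball, and $u_0$ belongs to every $H^s$.
\end{thm}

Since $H^s\subset C^1$ for $s>5/2$, we obtain

\begin{cor}
In dimension three, the right invariant $H^1$ metric on $\mathcal D^s_{\mu,0}$ is geodesically incomplete for every $s>5/2$.
\end{cor}

The proof has three ingredients.

First, many weak packets of vorticity streaming past a hyperbolic point, at many scales, can multiply its strain rate by a large factor. They can maintain the new rate for a very long time.

Second, such a flow can manufacture the packets of its successor. It stretches a tube of tiny flux $\gamma$ until the tube is exponentially thin, and then turns it into the contracting direction. A still smaller smooth perturbation bends the tube into about $1/\gamma$ turns, and compression makes these into a coil. The averaged vorticity of the coil can be prescribed.

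Third, we never prove that these flows are stable. Given any velocity in a suitable convex set, we design initial data adapted to its whole history. A fixed point of this procedure is an exact solution.

Several ideas come from earlier work. Hiding successive stages in superpolynomially small perturbations is the strategy of \cite{O,ABC}, and \cite{ABC} also selects initial data by conditions at a later time. Gaining flux by helical bending is the dynamo mechanism of Parker \cite{P}; compare \cite{CG}. The plane waves in Lemma \ref{flip} are those of Craik and Criminale \cite{CC}, studied for $\alpha>0$ in \cite{FH}. We match invariant curves by the method of Melnikov and Lin \cite{L}.

\subsection{Outline}
Section 2 solves three control problems for linear flows. Section 3 constructs the hierarchy of hyperbolic flows from packets. Section 4 designs the initial data, and Section 5 finds a fixed point of a truncated problem. Section 6 shows that the truncation is never active.

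\section{One-forms in linear flows}

\subsection{The transport form of the equations}
After a dilation, $\alpha=1$. We identify vector fields with one-forms. For $v$ supported in a small interior ball, let $u[v]$ be the divergence-free solution of $(1-\triangle)u=v+\operatorname{grad}\pi$ that satisfies the boundary condition. Then $u=u[v]$ solves \eqref{ea} whenever
\begin{equation}\label{tr}
\partial_tv+\mathcal L_uv=0 .
\end{equation}
In that case $q=\curl v$ is transported as a vector field. In the ball, $u[v]$ is the sum of $k*q$, where $|\nabla^ik(x)|\le C_i|x|^{-i}$, and of an operator with smooth kernel applied to $q$. Its leading part on small scales is $G*v$, where
$$G(x)=\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big).$$
Indeed, $|\nabla(u[v]-G*v)|\le C\|q\|_{L^1}$. We put $U[v]=G*v-(G*v)(0)$. Splitting the kernel dyadically and integrating by parts gives
\begin{equation}\label{dy}
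|\nabla U[v](x)|\le C\sum_{r\in2^{\mathbb Z}}\min\Big\{r^{-2}\!\int_{B(x,r)}|v|,\ r^{-1}\!\int_{B(x,r)}|q|\Big\}.
\end{equation}
Exact forms generate no velocity. We shall often use the identity
\begin{equation}\label{cl}
a\,db-a'db'=(a-a')\,db-(b-b')\,da'+\text{an exact form}.
\end{equation}

Set $[q]=\sup_{x,r}r^{-1}\int_{B(x,r)}|q|$. If $|q|$ and the diameter of its support are at most $e^{CT}$, then
\begin{equation}\label{mo}
\|\nabla k*q\|_\infty\le CT[q]+e^{-T}.
\end{equation}
A volume preserving map with Lipschitz constant $L$ multiplies $[q]$ by at most $CL^3$. To see this, note that the $r/L$ neighborhood of the preimage of a ball of radius $r$ has volume at most $Cr^3$. The preimage is thus covered by $CL^3$ balls of radius $r/L$.

\subsection{Pulses}
Let $A(t)$ be a path of trace-free matrices, and let $\dot F=AF$, $F(0)=I$. Vectors evolve by $y(t)=F(t)y$ and covectors by $p(t)=F(t)^{-T}p$. A \emph{source} is a one-form $fp$, with $f\in C_c^\infty$ and $p$ constant. Its \emph{pulse} is
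$$P(t)=\nabla U[F(t)_*(fp)](0).$$
For trace-free $B$,
\begin{equation}\label{pu}
8\pi\,B:P(t)=\int f(y)\Big[\frac{3(p\cdot y)\,y(t)\cdot By(t)}{|y(t)|^5}+\frac{p(t)\cdot(B-B^T)y(t)}{|y(t)|^3}\Big]dy .
\end{equation}
The plane wave $f=e^{i\xi\cdot y}$ has pulse $i\,a(t)\otimes\xi(t)$, where $|\xi(t)|^2a(t)$ is the projection of $p(t)$ onto $\xi(t)^\perp$.

We use three matrices,
$$M_a=\vk\diag(-2,1,1),\qquad M_0=\diag(-3,1,2),\qquad M_s=\diag(-2,-1,3),$$
with $\vk=\sqrt{7/3}$. They lie in this order on an arc of the circle of trace-free diagonal matrices of norm $\sqrt{14}$. On this arc the entries satisfy $\lambda_1+1\le\lambda_2\le\lambda_3<2|\lambda_1|$.

For a constant path on the arc we take sources $\partial_1g\,dy_1$, where $g\in C_c^\infty(\R^3)$ and $\partial_1g=0$ near $y_1=0$. Write $y_\perp=(y_2,y_3)$. There are two types of profile $g$.
\begin{itemize}
\item A \emph{lateral} profile vanishes near $y_3=0$.
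\item A \emph{ring} is $g_0(y_1)g_1(|y_\perp|)$, where $g_0\neq0$ is even and monotone on each half-line, and $g_1=1$ near $0$. Rings are used only at $M_0$.
\end{itemize}
Their pulses decay exponentially. For $t<0$ this is clear from \eqref{pu}, and for $t>0$ one first subtracts $dg$. Let $\Pi$ be the orthogonal projection of matrices that removes the infinitesimal rotation about $e_1$.

\begin{lem}\label{steady}
\textup{(a)} If $M$ is on the arc and $B$ is tangent to the arc at $M$, some lateral profile, depending smoothly on $(M,B)$, has $\int P\,dt=B$. At $M_0$, the sum of a ring and a lateral profile has $\int P\,dt=M_0$.

\textup{(b)} At $M_0$, for each $\theta>0$ there are finitely many profiles, each lateral or equal to the ring in \textup{(a)}, and Schwartz functions $\psi_i$ with values in linear forms, such that their pulses satisfy
$$\Big\|\Pi\Big(h-\sum P_i*\psi_i*h\Big)\Big\|_\infty\le\theta\|\dot h\|_\infty$$
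for every bounded Lipschitz path $h$ of trace-free matrices.
\end{lem}

\begin{proof}
(a) Take $f=\partial_1g$ odd in $y_1$ and even in $y_2,y_3$. Then $P$ is diagonal, and
$$8\pi\,M:P=-\frac d{dt}\int f(y)\,y_1|y(t)|^{-3}dy .$$
For a lateral profile the last integral vanishes at $t=\pm\infty$, so $\int P\,dt\perp M$. For a ring it vanishes at $-\infty$, and at $+\infty$ it tends to $2\pi\int f(y_1,0)\operatorname{sgn}y_1\,dy_1\ne0$. Finally, take a lateral profile with $fy_1\ge0$, concentrated near $y_2=0$. Formula \eqref{pu} with $B=\diag(0,1,-1)$ shows that $\int P\,dt\ne0$. This proves (a).

(b) We claim that for each real $\tau$ the matrices $\Pi\int e^{i\tau t}P\,dt$ span the complexified range of $\Pi$. Suppose that a trace-free $B$ with $B_{23}=B_{32}$ annihilates them. Let $m(y)$ be the integral in $t$ of $e^{i\tau t}$ times the bracket in \eqref{pu}. On $y_1y_3\neq0$ this function is independent of $y_1$. It tends to zero as $y_1\to\infty$, so it vanishes.

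Fix $y_1=\pm1$ and $y_3=\pm2$, and continue $m$ analytically in $y_2$ toward $\pm i\sqrt5$. We have
$$y(t)\cdot y(t)=e^{2t}(e^{-8t}+4e^{2t}+y_2^2),$$
which acquires a single double zero, at $t=0$. The leading singularity of $m$ gives $y\cdot By=0$ for all $y=(\pm1,\pm i\sqrt5,\pm2)$. Hence $B=cM_0+B'$ with $B'$ skew. The two terms decouple by parity, and the singularity of the second gives $B'=0$. Integrated by parts, the first is a nonzero multiple of $c\tau y_1\int e^{i\tau t}|y(t)|^{-3}dt$, so $c\tau=0$. If $\tau=0$, the ring gives $c=0$. This proves the claim.

Let $\chi$ be a cutoff equal to $1$ near $0$. A partition of unity in $\tau$ yields $\psi_i$ with $\sum\Pi\widehat P_i\widehat\psi_i=\chi(\tau/R)\Pi$. The error in (b) is then at most $CR^{-1}\|\dot h\|_\infty$.
\end{proof}

\subsection{Exchanging the unstable and stable directions}
Consider continuous trace-free paths $A(t)$ that tend to $M_0$ as $|t|\to\infty$ and commute with the reflection of $y_2$. We give them the supremum norm. Let $e^\pm$ be the unit vectors, and $p^\pm$ the unit covectors, that decay fastest as $t\to\pm\infty$. They lie in the $(1,3)$ plane and depend smoothly on $A$. At $M_0$ we have $e^+=p^-=e_1$ and $e^-=p^+=e_3$. Always $p^\pm\cdot e^\pm=0$, so
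$$d(A)=p^+\cdot e^-$$
vanishes exactly when $e^-\parallel e^+$. Call a source \emph{admissible} if it is $(e^+\cdot\nabla g)\,p^-$, with $g$ supported where $(p^-\cdot y)(p^+\cdot y)y_2\ne0$. By \eqref{pu}, its pulse decays exponentially.

\begin{lem}\label{flip}
There is a $C^1$ family of paths $A_\varsigma$, $0\le\varsigma\le\varsigma_0$, with $A_0=M_0$, such that $\partial_\varsigma A_\varsigma$ is the pulse along $A_\varsigma$ of an admissible source. The source is a Lipschitz function of $\varsigma$. The function $d(A_\varsigma)$ is positive for $\varsigma<\varsigma_0$ and has a simple zero at $\varsigma_0$.
\end{lem}

\begin{proof}
We first use plane waves. Take $\xi=(1,0,1)$ and $c=(1,0,-1)$. Along $M_0$, a multiple of $a\otimes\xi$ is
$$B(t)=h(t)\,e^{tM_0}(c\otimes\xi)e^{-tM_0},\qquad h>0,\quad \int h=1 .$$
The path $M_0+\varsigma B$ has $F(t)=e^{tM_0}(I+\varsigma\int_0^th\;c\otimes\xi)$. Thus $\xi(t)$ does not depend on $\varsigma$, and $B$ remains a multiple of the plane wave pulse. Let $h_\pm$ be the integrals of $h$ over the two half-lines. Then $e^-\parallel e_3+\varsigma h_-c$ and $e^+\parallel e_1-\varsigma h_+c$. The determinant of these two vectors is $\varsigma-1$.

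Next we show that along any path, if $e^+\cdot\xi\neq0$ and $\xi_2=0$, then $a\otimes\xi$ is a uniform limit of admissible pulses. Let a finite matrix measure $\mathsf B$ annihilate those pulses, and for general $\xi$ put
$$n(\xi)=(e^+\cdot\xi)\int a(t)\otimes\xi(t):\mathsf B(dt).$$
The integrand, with its prefactor, is at most $|e^+(t)||p^-(t)|\le C$. So $n$ is homogeneous of degree zero and continuous away from $0$. Its inverse Fourier transform is continuous off the two planes $p^\pm\cdot y=0$, and hence is supported on them. Some derivative $\partial_{p^-}^i\partial_{p^+}^in$ therefore vanishes. Since $n$ is bounded, this gives
$$n(\xi+\tau p^+)-n(\xi)=n(\xi+\tau'p^-+\tau p^+)-n(\xi+\tau'p^-).$$
Let $\tau'\to\infty$ and then $\tau\to\infty$. We get $n(\xi)=n(p^+)=0$, and the Hahn--Banach theorem applies. By symmetrization we may take $g$ even in $y_2$.

Near the segment $\{M_0+\varsigma B:0\le\varsigma\le2\}$, normalize the plane wave pulse to equal $B(0)$ at $t=0$. This is a Lipschitz vector field on the space of paths, equal to $B$ on the segment. By a locally Lipschitz partition of unity it is approximated, uniformly and as closely as we wish, by a locally Lipschitz field of admissible pulses. The new field is bounded. Its integral curve from $M_0$ thus exists up to $\varsigma=2$, and is $C^1$ close to the segment by Gronwall's inequality. Only finitely many profiles occur along this compact curve.
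\end{proof}

\subsection{Bending a line}
Write $A_*=A_{\varsigma_0}$ and $e_*=e^-$. For this path $p^+=\pm p^-$, and we put $p=p^+$. Let $e=e_*$, and write $y=\zeta e+z$ with $z\in e_*^\perp$. Let $\nu$ be the projection $y\mapsto z$, and $\nu(t)=\nu F(t)^{-1}$. If $w(t)=G*F(t)_*v$, then to first order $v$ moves the line $\R e$ by the \emph{displacement}
$$\zeta\longmapsto\int\nu(t)\,w(t,\zeta e(t))\,dt .$$

\begin{lem}\label{bend}
There are $g_1,g_2\in C_c^\infty(e_*^\perp)$, supported where $(p\cdot z)z_2\ne0$, such that the displacements of $e^{i\zeta}g_1(z)p$ and $e^{i\zeta}g_2(z)p$ are $e^{i\zeta}$ times two independent vectors.
\end{lem}

\begin{proof}
For $n=p$ or $n=e_2$, the $n$ component of the vector is a multiple of $\int_{e\cdot\xi=1}\widehat g\,I_n$, where
$$I_n(\xi)=\int\frac{(n(t)\times\xi(t))\cdot(p(t)\times\xi(t))}{|\xi(t)|^4}\,dt .$$
The integrand is at most $|n(t)||p(t)||e(t)|^2$, which is integrable. Also $I_n(\xi+\tau p)\to0$ as $\tau\to\infty$. If the component vanished for all $g$, then $I_n$ would be polynomial in the direction $p$. It would then vanish on $e\cdot\xi>0$.

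But $I_p>0$. For $n=e_2$ and $\xi_2=1$ the integrand is at most $|p(t)|/|n(t)|$, which is integrable. As $\xi\to n+p$, the integral tends to $-\int|n|^2|p|^2(|n|^2+|p|^2)^{-2}dt<0$. Finally, $I_p$ is even in $\xi_2$ and $I_{e_2}$ is odd. So we may take $g_1$ even and $g_2$ odd.
\end{proof}

For these forms, $w$ and $\nabla w$ are $O(e^{-10|t|})$ on the line. Indeed, the support stays a fixed distance from the line while the frequency $1/|e(t)|$ grows exponentially, and one integrates by parts in $\zeta$.

Now let $H:\R\to e_*^\perp$ have $\widehat H\in C_c^\infty(\R\setminus0)$. Superposing the forms $\tau^2e^{i\tau\zeta}g_i(|\tau|z)p$ gives a form $v_H$, rapidly decreasing in $\zeta$, such that
\begin{equation}\label{vH}
\text{$v_H$ has displacement $H$},\qquad|\nabla w(t,\zeta e(t))|\le Ce^{-10|t|}\sum_\pm|H_\pm'(\zeta)|.
\end{equation}
Here $H_\pm$ are the positive and negative frequency parts of $H$.

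For an admissible source, the \emph{slope} $S(\zeta)=\int\nu(t)\nabla w(t,\zeta e(t))e(t)\,dt$ is bounded with all its derivatives and vanishes at infinity. Cutting off a $\zeta$-primitive of $v_H$, we see that slopes approximate $H'$ in every $C^i(\R)$. Hence, for even $j$, we can fix admissible sources $v_1,\dots,v_{2j}$ whose slopes $S_i$ have linearly independent jets of order $j-1$ at $0$. Approximating $-p/(1+\zeta^j)$ and correcting the jet, we also obtain a source $v_*$ whose slope $S_*$ satisfies
\begin{equation}\label{Sstar}
p+S_*=O(\zeta^j),\qquad 1+p\cdot S_*(\zeta)\ge c_j\min(\zeta^j,1).
\end{equation}
We dilate these sources so that their supports lie in $\{|y_2|\ge R_j,\ |p\cdot y|\ge R_j\}$, with $R_j$ large.

\section{A hierarchy of hyperbolic flows}

\subsection{Parameters}
The flow consists of \emph{generations} $n=1,2,\dots$. Each has a large integer $m=m_n$ and a large number $T=T_n$, with $T_{n+1}=m_{n+1}^8T_n$. Put
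\begin{equation}\label{par}
\begin{array}{c}
j=2m^2,\qquad\Lambda=T/m^{20},\qquad K=e^{T/m^8},\\[2pt]
\beta=e^{-T/m^6},\qquad\gamma=e^{-T/m^4},\qquad\ell=e^{-T/m^2},\qquad\rho=\beta^{1/2}e^{-T}.
\end{array}
\end{equation}
Constants $C,c$ are absolute, while $C_j,c_j,C_m,c_m$ depend on their subscripts. We take $m_1$ so large that each of $K,1/\beta,1/\gamma,1/\ell,e^T$ exceeds every absolute power of the preceding one that occurs below. We write $a\lk b$ for $a\le K^Cb$.

After $j$ we choose a gain $\Gamma=\Gamma(m)\ge m^{30}$. We then put $\varepsilon=E(m)/T$, with $E(m)$ so large that $\Gamma/\varepsilon$ and $\varepsilon^{-1}\log E$ are much smaller than $\Lambda$. Constants $C_j$ do not depend on $\Gamma$ or $E$. Every estimate holds once $T$ is large in terms of $m$, and $o(1)$ refers to this limit. We let $m_n\to\infty$ by unit steps, so slowly that $T_n$ is always large enough for $m_n+1$.

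\subsection{The nominal gradient}
We work in a frame that moves with one particle, so that $u(t,0)=0$. The origin of time is shifted freely. In the \emph{outer units} of a generation, the ambient velocity gradient is $M_a$.

\emph{Level} $s=0,1,\dots$ has radius $e^{-s}$. While it is switched on, it changes the \emph{nominal gradient} $M(t,x)$ inside this radius by a small increment. Going inward there are five zones; rounding their lengths is immaterial.
\begin{itemize}
\item[I.] Steps of length $\varepsilon$ along the arc lead from $M_a$ to $M_0$.
\item[II.] Each level multiplies the gradient by $e^\varepsilon$, until it is $\Gamma M_0$.
\item[III.] These levels are used twice. They lead along the dilated arc, first from $\Gamma M_0$ to $\Gamma M_s$, and later from $\Gamma M_0$ to $\Gamma M_a$.
\item[IV.] These levels add $A_{\varepsilon}-A_0$, $A_{2\varepsilon}-A_\varepsilon,\dots$, in the inner units below. They stop just before $\varsigma_0$.
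\item[V.] After a gap of $\sqrt T$ levels comes a last level, with no nominal increment.
\end{itemize}
The \emph{rate} $\sigma(s)$ is $1$ in zone I, grows by $e^\varepsilon$ per level in zone II, and is $\Gamma$ afterwards. In \emph{inner units}, the last level has radius $1$ and rate $1$. We write $B_r$ for centered balls.

Levels are switched on from the outside in, and off from the inside out, at intervals $1/\sigma(s)$. In inner units the schedule is as follows.
\begin{itemize}
\item The generation starts at time $-T-\Lambda$. By time $-T$ zones I--III are on, with central gradient $M_s$.
\item Zone III is switched off during $[-2\Lambda,-\Lambda]$.
\item Zone IV acts around time $0$.
\item Zone III is switched on again during $[\Lambda,2\Lambda]$, with central gradient $M_a$. Zones I--III then stay on.
\end{itemize}
Define $t'<t''<T/3$ by
\begin{equation}\label{times}
e^{3\vk t''}=\ell/\rho,\qquad e^{3\vk(t''-t')}=\gamma^{-3/4}.
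\end{equation}
Generation $n+1$ starts at $t''$. Its outer unit of time is the present inner unit, and its outer unit of length is $\rho e^{\vk t''}=\ell e^{-2\vk t''}$. The starting times converge to a finite time $t_*$. Moreover $t_*-t''\le\Lambda_{n+1}\le\log K_n$, and $e^{T_{n-1}}=K_n$.

Generation 1 needs three changes.
\begin{itemize}
\item Its zone II is longer, with gain $T^2$. Its whole life is then $O(1/T)$ in outer units.
\item Each level of zones I and II is regarded as on since $\sqrt T/\sigma(s)$ before the initial time.
\item Its ambient gradient is $\nabla U_0$. Here $U_0$ is a dilate of a fixed smooth divergence-free field, equals $M_ax$ for $|x|\le r_0=e^{T^2}$, and vanishes for $|x|\ge2r_0$.
\end{itemize}
The physical outer units of generation 1 are time $1$ and length $e^{-3T^2}$. All velocities are considered on $|x|\le4r_0$.

\subsection{Admissible velocities}
Let $\mathcal U$ be the set of divergence-free fields, defined until $t_*$, such that $u(t,0)=0$ and
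\begin{equation}\label{class}
|\nabla u-M|\le\Delta,\qquad |\nabla u_1-M^Te_1|\le\theta\Delta\ \text{ in zone II}.
\end{equation}
Here $\theta$ is a small absolute constant. To define the \emph{tolerance} $\Delta$, let $\Delta_0$ be the innermost tolerance of the preceding generation, or $C/T$ if $n=1$. From time $t'_{n-1}$ on, and for $|x|\le e^{\sqrt T}$, we replace $\Delta_0$ by
\begin{equation}\label{tol}
\Delta=\begin{cases}
C(\Delta_0+\varepsilon)e^{C\varepsilon s_+}&\text{up to the end of zone I},\\
C(\Delta_0\sigma^{1/2}+\varepsilon\sigma)&\text{in zone II},\\
C(\Delta_0\Gamma^{1/2}+\varepsilon\Gamma)e^{C\varepsilon s'}&\text{in zones III and IV}.
\end{cases}
\end{equation}
These are outer units, $s'$ is counted from the start of zone III, and each constant is large compared with the earlier ones.

Let $\delta_0$ be the value of \eqref{tol} at $\varsigma_0$, in inner units. Let $\mu=C_j\delta_0$, with $C_j$ large. Zone IV stops at the last level where $d(A_\varsigma)\ge\mu$. The tolerance is $\delta_0$ in the outer half of the gap and $C_j\mu$ further in.

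The innermost tolerance, in inner units, is thus $C_j(\Delta_0\Gamma^{-1/2}+\varepsilon)$. We take $\Gamma^{1/2}\ge2C_jm^8$. Induction on $n$ then gives $\Delta/\sigma\le C_m/T$ throughout generation $n$. The set $\mathcal U$ is convex. It contains $-\frac13\curl(x\times\widetilde Mx)$, continued by $U_0$, where $\widetilde M$ is $M$ smoothed in $\log|x|$.

Errors of size $C_m/T$ have bounded integral over times $C_mT$. Suppose that $M=\diag(\lambda_1,\lambda_2,\lambda_3)$ along a trajectory of $u\in\mathcal U$. The Riccati equation for slopes gives the usual \emph{cone estimates}.
\begin{itemize}
\item A fixed cone about $e_1$ is invariant for vectors in backward time and for covectors in forward time. It shrinks to aperture $C_m/T$. In it vectors evolve at rate $\lambda_1$, and covectors at rate $-\lambda_1$.
\item Vectors outside this cone stay outside, and evolve at a rate between $\lambda_2$ and $\lambda_3$.
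\item If $\lambda_3-\lambda_2\ge c_m$, a fixed cone about $e_3$ is forward invariant, with rate $\lambda_3$.
\end{itemize}
Rate $\lambda$ means that lengths change by $\exp\int\lambda$, up to a factor $C_m$. The estimates apply to tangent vectors. They also apply to chords, by averaging $\nabla u$ over segments. Nominal rates vary by $O(\varepsilon\sigma)$ per level, so trajectories at comparable radii have the same rates in this sense.

The \emph{exposure} of a trajectory is $\int|M(t,x(t))|\,dt$. Its exponential, raised to a fixed power, bounds the local distortion of the flow. Consider a trajectory that recedes from inner radius $r\le1$, forward or backward in time, at a rate comparable to $|M|$. Between the start of the generation and $t_*$ its exposure is at most $C\Lambda+C\log(1/r)$. Also, the entire flow up to inner time $-T$ is $K^C$-bi-Lipschitz.

\subsection{Packets}
Fix $u\in\mathcal U$. Generation $n$ uses one scalar $\varphi$ transported by $u$. At time $t'_{n-1}$ it is linear, with gradient within an angle $C_m/T$ of $e_1$; we choose it in Section 4. For $n=1$ it is initially $x_1$. Its level sets are called \emph{leaves}.

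A packet is attached to a level and to an emission time. We describe it in units where the level has radius and rate $1$, and the emission time is $0$. Its \emph{model} is a source $fp$ of Section 2, carried by the corresponding linear flow. The vorticity of the model avoids a ball about the origin.

Inside a smaller ball we replace $u$, using a cutoff, by the nominal linear field of the level. Before the initial time and after $t_*$ we use this linear field everywhere. Call the result $\tilde u$. The cone estimates apply to it. The modification never touches the vorticity of the packet during the life of $u$.

Transport $\varphi$ by $\tilde u$. At time $0$, compose it with the increasing function that makes it equal $p\cdot x$ on the line $\R p$. Mollify this function at relative scale $T^{-2}$, and call the composite $\tilde\varphi$.

For $t\ge0$, let $Y_t(x)$ be the point of the plane $x_1=0$ whose image at time $t$ has the same coordinates $x_\perp$ as the image of $x$. It is independent of $t$ for $t\geq t_*$, and we call this value $Y$. The packet is the transported form that equals, at time $0$,
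\begin{equation}\label{pack}
v=\partial_1g(\tilde\varphi,Y)\,d\tilde\varphi\ \text{ in zones I--III},\qquad v=f\,d\tilde\varphi\ \text{ in zones IV and V}.
\end{equation}

Let $P(t)=\nabla U[v(t)](0)$, and let bars denote the model. Let $\delta\ge\varepsilon$ be the largest tolerance within $\log T$ levels of the packet.

\begin{lem}\label{packet}
Uniformly in $u\in\mathcal U$:

\textup{(i)} $\nabla U[v]-\nabla U[\bar v]=o(1)$ for bounded $t$.

\textup{(ii)} $|\nabla U[v](t,x)-1_{|x|<1}P(t)|\le C_m\exp(-c_m|t|-c_m|\log|x||)$. In zones IV and V there is an additional term $T^{-1/3}$. At each point it is present for at most $C_m$ packets.

\textup{(iii)} $|P-\bar P|+|\partial_t(P-\bar P)|\le C\delta e^{-c|t|}+T^{-9}$.

The model satisfies \textup{(ii)} with constants depending only on the source, as do those in \textup{(iii)}.
\end{lem}

\begin{proof}
Write $\delta_t$ for a bound $C\delta(1+|t|)^C$. For $|t|\le\log^2T$, along trajectories from a bounded set, $\nabla\tilde u$ is within $\delta_t$ of the model matrix. So the flow, its derivative and the inverse derivative agree with the model up to a relative error $\delta_t$ in norm.

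At time $0$, the cone estimates give $\tilde\varphi=p\cdot x+O(\delta)$ and $Y_t=x_\perp+O(\delta)$. On the support of $v$ we have $|\nabla\tilde\varphi|\le C_m$. Since $\tilde\varphi$ is monotone in a cone of directions, also $\int|\nabla\tilde\varphi|\le C$ there. By \eqref{cl}, $v-\bar v$ is an exact form plus a form of $L^1$ norm $O(\delta)$. This proves (i).

We have $P=\int v\cdot\Theta$ and $\partial_tP=\int v\cdot[\tilde u,\Theta]$, where the entries of $\Theta$ are divergence-free fields homogeneous of degree $-2$. Suppose that $t<0$, or that the packet is in zone IV or V. Then $|x|\approx\|F(t)\|$ on the support, and $\|F(t)^{-1}\|/\|F(t)\|^2$ decays exponentially. This gives (iii) for $|t|\le\log^2T$ in these cases.

For all $t<0$ we have $|v|\le C_me^{-c_m|t|}$, and the support has bounded volume. So \eqref{dy} gives
\begin{equation}\label{dec}
\|\nabla U[v(t)]\|_\infty\le C_me^{-c_m|t|}.
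\end{equation}

\emph{Zones I--III, $t>0$.} Subtract the exact form $d[g(\tilde\varphi,Y_t)]$, with both arguments transported. What remains is
$$v^+=-\partial_\perp g(\tilde\varphi,Y_t)\,dY_t+\big[\partial_1g(\tilde\varphi,Y)-\partial_1g(\tilde\varphi,Y_t)\big]d\tilde\varphi .$$
Its support recedes from the origin. Let $L_i=\int_0^t\lambda_i$ along the trajectory. At time $t$ we have $|dY_t|\le C_me^{-L_2}$. The curves defining $Y_t$ and $Y$ then both lie in the thin cone about $e_1$, and have length at most $C_me^{L_1}$. Pulling back their endpoints gives $|Y-Y_t|\le C_m\delta e^{L_1-L_2}$. For $t\le\log^2T$, we may replace $C_m\delta$ here by $\delta_t$.

In this range, therefore, $v^+$ differs from its model by $\delta_te^{-\lambda_2t}$ in $L^1$, when the two are compared at the same particle. Positions differ by $\delta_te^{\lambda_3t}$. On the support, $|x|\ge ce^{\lambda_3t}$ for lateral profiles and $|x|\ge ce^{\lambda_2t}$ for rings. The errors in (iii) are $\delta_te^{-(\lambda_2+2\lambda_3)t}$ and $\delta_te^{(\lambda_3-4\lambda_2)t}=\delta_te^{-2t}$ respectively.

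For general $t$, let $\psi$ be the coordinate $x_1$ transported from time $0$. Then $|v^+|\le C_me^{-c_mt}\partial_1\psi$, and $\psi$ is bounded on the support. So the integral of $|v^+|$ on each line parallel to $e_1$ is at most $C_me^{-c_mt}$. Only $O(1+t)$ scales matter in \eqref{dy}, and \eqref{dec} follows.

\emph{Zones IV and V, $t>0$.} These packets cross zone III before time $\Lambda$. After the pulse they meet a time-independent diagonal $M$, whose gap $\lambda_3-\lambda_2$ does not increase along their way. The angle of a position vector with $e_3$ is thus at most $C_m/T$ divided by the gap, and the rate is $\lambda_3$ even where the gap closes.

Hence $|x|\approx e^{L_3}$ on the whole packet, up to a factor $C_m$. The quantity $\log|x|$ solves one autonomous equation, with Lipschitz constant and error $C_m/T$. It follows that at most $C_m$ of these packets have comparable radii.

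Modulo exact forms, $v$ equals
$$v^+=[fp-(p\cdot e^+)\,dg]-(\tilde\varphi-p\cdot x)\,df$$
at time $0$. The bracket annihilates $e^+$. Therefore
$$|v^+(t)|\le C_m(e^{-L_2}+\delta e^{-L_1}),\qquad |q(t)|\le C_me^{L_3}.$$
Slicing along the contracting and the expanding direction shows that the support meets a ball of radius $r$ in volume at most $C_m\min(e^{L_1}r^2,e^{-L_3}r)$. The term of scale $r$ in \eqref{dy} is then at most
$$C_m\min\big\{re^{-L_2},\ (e^{-c_mt}+\delta)\min(1,e^{L_2}/r)\big\}.$$
The sum is at most $C_m(e^{-c_mt}+\delta)^{1/2}$. At radii not comparable to $e^{L_3}$ we use instead the bound $C_m\|v^+\|_1e^{-2L_3}\le C_me^{L_2-L_3}\le C_me^{-c_mt}$.

In all cases these bounds give (iii) for $|t|\ge\log^2T$. The support lies in $|x|\le Ce^{C|t|}$, and $U[v]$ is biharmonic near $0$. Interpolating \eqref{dec} with the resulting far and near field bounds gives (ii).
\end{proof}

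\subsection{The velocity of all the packets}
While a level of zones I--III is on, it emits a packet at every multiple of $T^{-2}$, in its own units. Each has weight $\varepsilon T^{-2}$ and the profile of Lemma \ref{steady}(a). Levels that stay on emit until $\sqrt T$ after $t_*$.

For a level of zone II, let $h(t)=T^{-2}\sum(P-\bar P)$ be the total error of these packets. We add packets with the profiles of Lemma \ref{steady}(b), at the same times $t_0$, with weights $-\varepsilon T^{-2}(\psi_i*h)(t_0)$.

Each level of zone IV emits the source of Lemma \ref{flip} at time $0$, with weight $\varepsilon$. Zone V emits $\mu v_*+\sum c_iv_i$ at time $0$. The vector $c=c^n$, with $|c|\le\mu$, is still free.

Let $U$ be the sum of the fields $U[v]$ of all packets, generation $n$ being counted from time $t'_{n-1}$. We include the field of the transported form $-\triangle U_0$.

\begin{prop}\label{close}
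For every $u\in\mathcal U$, the field $U$ satisfies \eqref{class} with $\Delta/2$ in place of $\Delta$. Before $t'_n$, if zone V of generation $n$ is omitted, the error is at most $\delta_0/2$ in zone IV and inside it.
\end{prop}

\begin{proof}
The form $-\triangle U_0$ is deformed by $O(1/T_1)$. Earlier generations contribute at most $\Delta_0$, by induction. Later ones are negligible outside their own regions, by (ii). By (i), (ii) and dominated convergence, the present generation contributes at $x$ the sum of the pulses of the levels outside $x$, plus an error $C\varepsilon\sigma$.

The model pulses of one level add up to its nominal increment, up to discretization errors and transients near its switching times. These times are staggered, so all these errors total $C\varepsilon\sigma$. By (iii), the actual pulses of level $s$ differ from the model pulses by a total of $C\varepsilon\Delta(s)$. The exponential weights in \eqref{tol} absorb this in zones I, III and IV. The $O(\log T)$ levels next to a jump of $\Delta$ are negligible. Zone V contributes $C_j\mu$.

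In zone II we have $\sum_{s'\le s}\varepsilon\Delta(s')\le3\Delta(s)$, so we need a small constant per level. Consider first the rotation about $e_1$. This component of a pulse is a multiple of $\int v\cdot(e_1\times x)|x|^{-3}$, and it vanishes for the model. The angle between $\nabla\tilde\varphi$ and $e_1$ is driven only by $\partial_2\tilde u_1$ and $\partial_3\tilde u_1$, which are $O(\theta\delta)$. So the component is at most $C\theta\delta e^{C|t|}$ for bounded $t$. For large $|t|$ we use (iii). If $\theta$ is small, its sum over the level is at most $\varepsilon\Delta/100$. It does not affect $\nabla U_1$.

For the other components, (iii) gives $\|\dot h\|_\infty\le C\delta$. We use Lemma \ref{steady}(b) with a parameter much smaller than $\theta$. The added packets have relative weight $O(\delta)$, so their own errors are $o(\delta)$. They reduce the error of the level to $\theta\varepsilon\Delta/100$, apart from negligible transients.
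\end{proof}

\section{The initial data}

Fix $u\in\mathcal U$, the vectors $c^n$, and a path $x_c(t)$ for the origin of the frame. From now on $u[v]$ denotes the velocity in this frame, with its value at $0$ subtracted. All forms are transported by $u$.

The initial form is $v^0+\sum_{n\ge1}v^n$. The term $v^0$ consists of $-\triangle U_0$ and the packets of generation 1, mollified. Their vorticity is bounded and its trajectories have bounded exposure. A sufficiently fine fixed mollification therefore changes their velocity gradient by at most $T_1^{-3}$ until $t_*$.

The term $v^n$ is the sum of a \emph{tube} and a \emph{bending form}, which together will produce generation $n+1$. We define them by induction, in the inner units of generation $n$. Put
$$D(t)=e^{-T-t}\quad(t\le0),\qquad D(t)=e^{-T+\vk t}\quad(t\ge0).$$

\subsection{The tube}
Let $a$ be a smooth compactly supported one-form in the $(x_1,x_2)$ plane, such that $da$ consists of two parts:
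\begin{itemize}
\item the \emph{core}, with integral $1$ and density at most $C\beta^{-2}$, in a square of side $\beta$ centered at $(0,K^{C_1}\beta^{1/2})$;
\item the \emph{sheath}, with integral $-1$ and bounded density, in a square of side $1/100$ centered at $(0,1/10)$.
\end{itemize}
At time $-T$ we want the form $\gamma\chi(x_3)a$, supported in $B_{1/2}$, with $\chi=1$ for $|x_3|\le1/4$. Its vortex lines in this slab are straight, and we label them by $z\in\R^2$.

The initial tube is the pull-back of this form by the flow up to time $-T$, the flow map being first mollified at scale $\beta^{10}$. Its $C^m$ norm is at most $\gamma\beta^{-Cm}$.

Let $q$ be its transported vorticity. Let $u^r$ be $k*(\chi q)$ minus its value at $0$, where now $\chi=1$ on $B_{3/2}$ and $\chi=0$ outside $B_2$.

The line through the center of the core meets $e_*^\perp$ once near the origin at time $0$. Call this particle \emph{marked}. By the cone estimates, its distance from the origin at $t''$ is $K^{C_1\pm C}$ in the outer units of generation $n+1$. It then lies near the plane $x_1=0$.

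\subsection{Matching the invariant curves}
Let $R^\flat$ be the velocity $u[\cdot]$ of $v^0+\dots+v^{n-1}$ and the tube, minus $U+u^r$. At each time multiply it by the largest factor in $[0,1]$ for which its $C^{j+3}(B_1)$ norm is at most $\delta_0$. To make this norm depend continuously on $u$, we first subtract from $R^\flat$ the analogue of $u^r$ for $v^0+\dots+v^{n-1}$. That term will vanish at the fixed point.

On $[-T,t']\times B_1$, let $b$ be the sum of this truncated field and $U$, with $c^n$ replaced in $U$ by a new vector $c$. Extend $b$, using a cutoff outside $B_{3/4}$, by the nominal central linear field. At earlier and later times use $M_sx$ and $M_ax$.

For small $|\zeta|$, solve $\dot y=b(t,y)$ separately for $t<0$ and $t>0$. We require $y=O(e^{3t/2})$ in the past, $y=O(e^{-t})$ in the future, and $e_*\cdot y(0^\pm,\zeta)=\zeta$. These weights lie in gaps of the nominal rates, and the nominal path is exponentially close to $A_*$ on $|t|\le\Lambda$, up to $O(\mu)$. So the implicit function theorem gives $y(t,\zeta)$, of class $C^{j+2}$ in $\zeta$.

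Let $J(\zeta)=y(0^-,\zeta)-y(0^+,\zeta)$. Linearize about $A_*$ and use Lemma \ref{packet}, Proposition \ref{close} and interior estimates. In $C^j$ we find
$$J'=\mu(p+S_*)+\sum c_iS_i+O(C_j\delta_0)+o(\mu).$$
The derivative in $c_i$ is $S_i+o(1)$. If $\mu/\delta_0$ is large, there is thus a unique $c$, of size $C_j\delta_0$, for which $J'=O(\zeta^j)$. We denote it by $\hat c^{\,n}$ and use it in $b$. By \eqref{Sstar},
\begin{equation}\label{J}
J(0)=0,\qquad c_j\mu\zeta^j\le p\cdot J'(\zeta)\le|J'(\zeta)|\le C_j\mu\zeta^j\qquad(|\zeta|\le\zeta_j),
\end{equation}
where $\zeta_j>0$ depends only on $j$.

From now on $F$, $e(t)=\partial_\zeta y(t,0)$ and $\nu(t)$ refer to the path $\nabla b(t,0)$. This path is $o(1)$ close to $A_*$ on bounded intervals, and $e(t)$ has no jump. Its invariant planes contain $e$ and are close to $p^\perp$. By dominated convergence, Lemma \ref{bend} and \eqref{vH} hold for it.

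Up to factors $K^C$, the size of $e(t)$ is $e^{3t}$ for $t<0$ and $e^{-2\vk t}$ for $t>0$. Also
$$|\nu(t)|\lk D(0)/D(t),\qquad |y_\zeta|+|y_{\zeta\zeta}|\lk|e(t)|.$$
Let $\bar x(t,\zeta)$ be the trajectory of $b$ that equals $y$ for $t<0$.

\begin{lem}\label{chord}
For $t\ge0$, $|\zeta|\le\zeta_j$ and $\zeta'$ between $0$ and $\zeta$,
$$|\bar x_\zeta-y_\zeta|\lk\zeta^je^{\vk t},\qquad|\bar x(t,\zeta)-\bar x(t,\zeta')|\gk\zeta^je^{\vk t}|\zeta-\zeta'| .$$
\end{lem}

\begin{proof}
The first bound follows from \eqref{J} and Gronwall's inequality. For the second, the chords of $\bar x$ and of $y$ solve linear equations whose matrices differ by at most $C_j\mu^2|\zeta|^{j+1}e^{2.1t}$. Let $n(t)$ be a decaying covector for the first equation, with $|n(0)|=1$. Then $|n(t)|\le Ce^{-t/2}$ and $|n(t)|\lk e^{-\vk t}$.

The chord of $y$ is $O(|\zeta-\zeta'|e^{-2.9t})$. Integrating from $t=\infty$, its pairing with $n(0)$ is at most $C_j\mu^2|\zeta|^{j+1}|\zeta-\zeta'|$. We can choose $n(0)=p+o(1)$. By \eqref{J}, the conserved pairing of $n$ with the chord of $\bar x$ is then at least $c_j\mu\zeta^j|\zeta-\zeta'|$.
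\end{proof}

The scalar $\varphi$ for generation $n+1$ is defined at time $t'$ by
$$\varphi\big(F(t')(\zeta e+z)\big)=\zeta/\ell\qquad(z\in e_*^\perp).$$

\subsection{The coil}\label{coil}
In this subsection we work at time $t''$, in the outer units of generation $n+1$. The functions $\varphi$ and $x_\perp\in\mathbb C$ are $K^C$-bi-Lipschitz coordinates. The packets of generation $n+1$, fewer than $K$ in number, add up to $f\,d\varphi$. Each coefficient is $K^C$-Lipschitz and supported in $|x|\le K^C$.

Call a particle \emph{safe} if, until $t_*$, it has exposure at most $C\log K$ and stays outside the inner ball $B_3$ of generation $n+1$. On a $K^{-C}$ neighborhood of a safe particle the flow is $K^C$-Lipschitz and avoids $B_2$. There is $R_0=K^C$ such that the packets lie in $|x|<R_0$ and all particles with $|x|\ge R_0$ are safe. We fix $C_1$ so that the position $z_0=x_\perp$ of the marked particle has $|z_0|\ge R_0$.

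\begin{lem}\label{design}
Given $C_2$, there is a curve $x_\perp=Z(\varphi)$ through the marked particle, depending continuously on our parameters, with the following properties on any range $|\varphi|\le K^C$ that contains the packets.

\textup{(a)} The curve is safe, $|Z|\lk1$ and $|Z'|\lk1/\gamma$.

\textup{(b)} For $r,r'\ge\gamma^{1/2}$, the set of $\varphi$ in an interval of length $r$ for which $Z(\varphi)$ lies in a given disc of radius $r'$ has measure $\lk rr'$.

\textup{(c)} The curve, with flux $\gamma$, equals $\curl(\tilde f\,d\varphi)+\curl a_1+a_2$. The measures $a_i$ lie near safe particles and have mass $\lk\gamma$. The transported form $(\tilde f-f)\,d\varphi$ has velocity gradient at most $K^{-C_2}$ on $[t',t_*)$.
\end{lem}

\begin{proof}
Let $N$ be an integer, equal to a large power of $K$ up to rounding. Let $\chi(x_\perp)$ decrease linearly in $|x_\perp|$ from $1$ at $R_0$ to $0$ at $2R_0$.

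Near its axis, the coefficient of each ring is a function of $\varphi$ alone. These functions all have the same sign for $\varphi>0$, and the opposite sign for $\varphi<0$. This remains true after the corrections in zone II, since those have relative size $O(\delta)$. Let $a(\varphi)$ be their sum, increased in absolute value by $N^{-1/3}$. Then
$$f\pm N^{-1/3}\chi=a(\varphi)\chi+\sum f_i .$$
Each $f_i$ is either a packet that is not a ring, or a ring minus $\chi$ times its axial value. The added term has safe vorticity of size $\lk N^{-1/3}$.

We split each $f_i$ into at most four pieces. At its emission time, each piece lies in half-strips $\{\xi\in I,\ \xi'\ge c\}$ of the leaves, made of safe particles. The coordinates are chosen as follows.
\begin{itemize}
\item For lateral profiles, $\xi'=\pm x_3$, $\xi=x_2$, and $I$ is bounded.
\item For rings, $\xi'$ is $\pm x_2$ or $\pm x_3$, $\xi$ is the other coordinate, and $|I|\lk1$.
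\item In zones IV and V, $\xi'=\pm x_2$ and $I$ is bounded. Here $\nabla\varphi$ is within $C_m/T$ of the direction $p^-$ of the local level, which is orthogonal to $e_2$ and varies slowly. We let $\xi$ be the coordinate orthogonal to both.
\end{itemize}
In each case the leaves are graphs of small slope over the strip. By the cone estimates the strips recede from the origin in forward time. In backward time the leaves themselves recede. So the strips are safe, and are carried to time $t''$ by $K^C$-bi-Lipschitz maps. We cut them at a height $K^C$, so large that their tops lie in $|x_\perp|>2R_0$ at time $t''$.

In each leaf we now build a loop based at $z_0$. It first runs once around each of $N$ equally spaced circles between radii $R_0$ and $2R_0$. Then it makes one excursion for each piece and each $\xi\in I\cap N^{-2}\mathbb Z$. The excursion goes to the top of the ray over $\xi$, by a radial segment and a circular arc in $|x_\perp|\ge R_0$. It descends the ray, returns along the graph $\xi\pm f_i/(Na)$, and retraces its way to $z_0$. The sign is fixed by orientation.

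Counting the graphs that pass a given point shows that the winding number of the loop is
$$N\Big(\chi+\sum f_i/a\Big)+O(K^CN^{2/3}),$$
with $C$ independent of $N$. The error is supported on safe particles. Let $\tilde f$ be $a/N$ times this winding number. The form $d\varphi$ only shrinks in backward time, so the last claim of (c) holds for large $N$.

As $\varphi$ leaves the range of a piece, its excursions enclose no area, and we retract them along themselves. The angles of the circular arcs are determined by continuity in time. We follow the top of each ray from its emission time. We follow the marked particle from inner time $0$ of generation $n$, when it lies near the $x_2$ axis. These angles are $O(T_{n+1})$ and depend continuously on the parameters.

Give each piece of the loop a parameter interval proportional to its length, or to its height in the strip. We obtain a loop $\mathcal Z(\varphi,\vartheta)$ of period $1$ in $\vartheta$. It is $K^C$-Lipschitz in both variables, and spends a time $\lk r'$ in any disc of radius $r'$. Set
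$$Z(\varphi)=\mathcal Z(\varphi,\vartheta(\varphi)),\qquad \vartheta'=a/(\gamma N),$$
with $\vartheta=0$ at the marked particle. Since $|\vartheta'|$ is $1/\gamma$ up to a factor $K^C$, (a) and (b) follow.

The field $\curl(\tilde f\,d\varphi)$ is the integral of the loops with weight $\gamma\,d\vartheta$, for the appropriate orientation. Each period of $Z$ lies within $K^C\gamma$ of the loops in its range of $\varphi$. The straight homotopy between them has area $\lk\gamma$, and there are $\lk1/\gamma$ periods. This proves (c).
\end{proof}

\subsection{The bending form}
Return to the inner units of generation $n$. Let $I=\{|\zeta|\le K^{C_3}\ell\}$, with $C_3$ large, and let $I'$ be its $\beta^2\ell$ neighborhood. Pull the curve of Lemma \ref{design} back to time $t'$ by $u$, and write it as
\begin{equation}\label{target}
(\text{marked particle})+F(t')(\zeta e+H(\zeta)),\qquad\zeta\in I,\quad H(\zeta)\in e_*^\perp .
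\end{equation}
Put
$$\omega_0=\rho/(\gamma\ell),\qquad\omega_1=\gamma^{1/4}\beta^{-2}\omega_0 .$$
Let $\omega(\zeta)$ equal $\omega_0$ on $I'$ and $\omega_1$ elsewhere. The cone estimates and \eqref{times} give
$$H(0)=0,\qquad |H|\lk\gamma^{1/4}\ell\omega_0,\qquad|H'|\lk\omega_0 .$$
Extend $H$ linearly to zero on $2I$, and restrict it smoothly to the frequencies $\gamma^3\le\ell|\tau|\le\gamma^{-3}$. This changes $H$ by $O(\gamma\rho)$. The kernels of the projections $H\mapsto H_\pm$ are $O(1/|\zeta|)$, with derivative $O(1/\zeta^2)$. Hence $|H'_\pm|\lk\omega$.

Take the form $v_H$ of \eqref{vH} and cut it off at $|\zeta|\le\ell\gamma^{-C}$. For large $C$, this changes $\nabla w$ on the line by at most $\gamma^5\omega_0$. Carry the result by the \emph{linear} flow $F$ to the time
$$-t_w,\qquad t_w=C_4\log(1/\gamma),$$
with $C_4$ large. It is then a form $a\,db$, with $b$ linear, supported in the cone about $e_1$.

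Pull these two scalars back to the initial time by $u$, and mollify them at a scale $\ell^C$, with $C$ large. This gives the initial bending form. Its $C^m$ norm is at most $e^{-T}\ell^{-Cm}$. We denote its velocity by $w$.

\section{The fixed point}

For large $n$, the inner units differ from the physical ones by at most $K_n^C$. By \eqref{par}, $\|v^n\|_{C^{m_n}}\le\exp(-T_n/m_n^5)$. Since $m_n\to\infty$, the initial form is $C^\infty$, with bounds independent of the parameters. It is supported in a ball as small as we wish.

Let $v(t)$ be its transport by $u$, and put $R=u[v]-U$. In physical units define
\begin{equation}\label{map}
\hat u=U+\min\big(1,\ T_1^{-2}/\|\nabla R(t)\|_\infty\big)R .
\end{equation}
The threshold $T_1^{-2}$ is negligible compared with every tolerance. So $\hat u\in\mathcal U$ by Proposition \ref{close}. Let $\hat x_c$ start at the given interior point and move with the physical velocity at $x_c$, truncated to length at most $1$.

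Give $\mathcal U$ the weak-$*$ topology on compact time intervals before $t_*$. Let $x_c$ range over the $1$-Lipschitz paths from that point, with the uniform topology. Then
$$(u,(c^n),x_c)\longmapsto(\hat u,(\hat c^{\,n}),\hat x_c)$$
maps a compact convex set into itself.

This map is continuous. Weak convergence in $\mathcal U$ implies locally uniform convergence of the flows, and hence of all the scalars, curves and weights above. By \eqref{cl}, the transported forms converge weakly. They are bounded, so their velocities converge in $C^1$, and in every $C^i$ away from their vorticity. The Schauder--Tychonoff theorem gives a fixed point, which we now fix.

\section{Removing the truncation}

We prove by induction on $n$ that the following holds.

\begin{prop}\label{step}
No truncation is active before $t'_n$. In the inner units of generation $n$, the velocity gradient of $v^n$ is at most $K^{-10}$ before $t'$. On $[t',t_*)$ it differs from that of the packets of generation $n+1$ by at most $K^{-10}$. After $t''$, the vorticity of $v^n$ avoids the inner ball $B_2$ of generation $n+1$.
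\end{prop}

The inner rate of generation $n$ is at most $K_n$. So these errors sum to much less than the threshold in \eqref{map}. The physical $L^1$ norm of the vorticity is exponentially small at each stage. This makes the truncation of $\hat x_c$ inactive, and the difference between $u[\cdot]$ and $U[\cdot]$ negligible.

Before time $-T$ the flow is $K^C$-bi-Lipschitz, so $v^n$ is negligible. For the same reason, the later forms contribute less than $e^{-m^3T}$ until $t'$, and we omit them.

On $[-T,t']$ we argue by continuity. Suppose that no truncation is active up to a time $t^+$, and that the vorticity of the tube satisfies
\begin{equation}\label{boot}
[q]\le\gamma^{2/3}.
\end{equation}
Then $u=b+u^r+w$ in $B_{3/4}$. We shall show that $[q]\lk\gamma^{3/4}$ and that $w$ is negligible. By \eqref{mo}, $R$ is then strictly below its threshold. So is $R^\flat$, by interior estimates, since the older vorticity avoids $B_2$. Hence $t^+$ can be increased to $t'$.

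\subsection{Coarse estimates for the tube}
Up to time $-T$ the vorticity is $\lk1$, so the flow map has two derivatives bounded by $K^C$. The tube at time $-T$ is therefore the intended one, moved by a map that is $\beta^5$ close to the identity in $C^1$.

Its ends leave $B_2$ after a bounded time. From then until $-2\Lambda$, its lines in $B_2$ are graphs over $x_3$ of small slope, at mutual distance $\lk D(t)$. Particles that have left have exposure $O(\Lambda)$. Thus
\begin{equation}\label{early}
[q]\le\gamma\beta^{-C}\qquad\text{for }t\le3\Lambda .
\end{equation}

Pair the core lines with the sheath lines. Match their points by $x_3$ until $-2\Lambda$, and by transport afterwards. Matched points are at distance $\lk D(t)$. Apply Stokes' theorem to the ruled surfaces between them. For $\psi$ supported in $B_2$ and in a ball of radius $r\ge D$, we obtain
\begin{equation}\label{pair}
\Big|\int\psi\cdot q\Big|\lk[q]\,rD\,\|\nabla\psi\|_\infty .
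\end{equation}
Together with \eqref{mo}, this gives
\begin{equation}\label{ur}
|u^r|\lk\gamma^{2/3}D,\qquad|\nabla u^r|\lk\gamma^{2/3}.
\end{equation}

Parametrize the line $z$ by particles $X_z(t,\zeta)$, with $e_*\cdot X_z(0,\zeta)=\zeta$. We shall use one linear estimate repeatedly. Suppose that $\dot Z=AZ+h$ on an interval $[t_0,t]$ containing $0$, where $A$ is within $C_m/T$ of the nominal central gradient. If $e_*\cdot Z(0)=0$, then
\begin{equation}\label{lin}
\sup|Z|/D\lk|Z(t_0)|/D(t_0)+\sup|h|/D .
\end{equation}
For $t<0$, integrate the most expanding component backward from $0$, and the other two forward. Until $-2\Lambda$ their rate is at most $-1$. For $t>2\Lambda$ all rates are at most $\vk$. The interval in between costs a factor $K^C$.

By \eqref{lin} and the cone estimates, for small $|\zeta|$,
\begin{equation}\label{sep}
\begin{array}{ll}
|X_z-X_{z'}|\lk|z-z'|D(t)&\text{for }t\le t'',\\[2pt]
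|X_z-X_{z'}|\gk|z-z'|D(t'')&\text{at }t'',\text{ if }\zeta\in I'\text{ and }|z_2-z_2'|\ge|z_1-z_1'| .
\end{array}
\end{equation}
For the lower bound, the chord is outside the contracting cone at time $-T$ by hypothesis. It is outside again at time $0$, because it is orthogonal to $e_*$. We shall see in \eqref{pos} that these particles remain in $B_1$. Finally, every chord changes between times $0$ and $t\le t''$ by a factor $\gk|e(t)|$.

\subsection{The bending field}

\begin{lem}\label{wlem}
Up to time $t^+$ we have $\|\nabla w\|_{C^1}\le\varpi:=\rho\ell^{-C}$, and
\begin{equation}\label{w}
|\nabla w(t,y(t,\zeta))|\,|e(t)|\lk\omega(\zeta)D(t)/D(0).
\end{equation}
If $t^+=t'$, the first bound persists until $t_*$, the support is safe, and
\begin{equation}\label{wint}
\int_{-T/2}^{t'}\nu(t)\,w(t,y(t,\zeta))\,dt=H(\zeta)+O(\gamma\rho)\qquad(\zeta\in I').
\end{equation}
\end{lem}

\begin{proof}
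The support recedes in backward time from $-t_w$, with exposure $C\log(1/\ell)$. On $|t|\le t_w$ the flow is $\gamma^{-C}$-bi-Lipschitz. This bounds the vorticity, and gives the first estimate until $t_w$.

On $|t|\le t_w$, \eqref{ur} gives $u-\nabla b(t,0)x=O(|x|^2+e^{-T/2})$. So the true and linear trajectories of the support differ by at most $\ell^2\gamma^{-C}$, while the form varies on scales at least $\ell\gamma^C$. Apply \eqref{cl} to the mollification and to this change of flow, and use \eqref{dy}. We find that $\nabla w$ is within $\ell^c\omega_0$ of its value for the linear flow.

With a similar error we may replace $y(t,\zeta)$ by $\zeta e(t)$. For $|\zeta|\le\ell^{3/4}$ these points are close. For larger $\zeta$ both are far from the support. So \eqref{vH} gives \eqref{w}, and the main term of \eqref{wint}, on $|t|\le t_w$.

For $|t|\ge C\log(1/\gamma)$, with $C$ independent of $C_4$, the support lies in the cone about $e_1$ if $t<0$, and near the plane $x_1=0$ if $t>0$. It recedes from the origin, and keeps a fixed angle from the curve $y$. Along its trajectories $|v|/|x|^2$ grows by at most $K^C$. In the past this is because $\lambda_3<2|\lambda_1|$. In the future it is because $|\lambda_1|=2\lambda_2$ at $M_a$.

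Hence $|\nabla w(t,y)|\le\gamma^{-C}\omega_0$ at these times, with $C$ independent of $C_4$. Since $|e(t)|D(0)/D(t)\lk e^{-4|t|}$, the range $|t|\ge t_w$ is negligible for large $C_4$. The receding support has exposure $C\log(1/\ell)$, which gives the remaining claims.
\end{proof}

\subsection{The shape of the tube}
By \eqref{early} we may assume $t^+\ge3\Lambda$. Compression amplifies slopes far more than $1/\gamma$, so \eqref{ur} is not sufficient. We need a better bound for the derivative of $u^r$ along the tube. Put
$$W(t,\zeta)=(\omega_0+\zeta^j)D(t)/D(0).$$

\begin{lem}\label{tangent}
For $|\zeta|\le\zeta_j$, as long as the particle has stayed in $B_{3/4}$,
\begin{equation}\label{tan}
|\partial_\zeta(X_z-\bar x)|\lk\omega(\zeta)D(t)/D(0)+\gamma^{1/3}W .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{lin}, \eqref{ur} and Lemma \ref{wlem},
\begin{equation}\label{pos}
|X-\bar x|\lk D(t)+|\zeta|(\omega_0+\varpi\zeta^j)D(t)/D(0).
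\end{equation}
For $t\ge0$ this is less than $e^{-T/2}$. Let $\mathcal N$ be the supremum of $|X_\zeta-y_\zeta|/W$ over the particles and times considered. It is finite. We claim that
\begin{equation}\label{self}
|\nabla u^r(X)X_\zeta|\lk\gamma^{1/3}(1+\mathcal N)W .
\end{equation}
This follows from \eqref{ur} if $W\ge\gamma^{1/3}|e(t)|$, or if $|X_\zeta|\ge2|y_\zeta|$.

In the remaining case $D\le\gamma\ell|e(t)|$. By \eqref{pos}, all particles with $|\zeta'-\zeta|\le\ell$ have stayed in the ball. On this range $W$ varies by at most a factor $C_j$, since $\ell^j<\omega_0$. All other particles are at a distance at least $r=K^{-C}\ell|e(t)|$.

Split the kernel $k$ smoothly at radius $r$. By \eqref{pair}, the outer part contributes $\lk\gamma^{2/3}D/\ell\le\gamma^{2/3}W$. For the inner part let $\tau=X_\zeta$, regarded as a constant vector. Since $\tau\cdot\nabla q=\curl(q\times\tau)$, we must estimate the convolution of $q\times\tau$ with a kernel that is $O(|x|^{-1})$ and has gradient $O(|x|^{-2})$.

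On the line $z'$, the measure $q\times\tau$ is $\partial_\zeta X_{z'}(\zeta')\times\tau\,d\zeta'$. Replace it by $y_\zeta(\zeta')\times y_\zeta(\zeta)\,d\zeta'$. Since $|\partial_\zeta X_{z'}|\gk|e(t)|$, the error contributes $\lk[q]\mathcal NW$. The new density is the same on every line, and is $\lk|e(t)|^2|\zeta'-\zeta|$.

The range $|e(t)||\zeta'-\zeta|\le K^CD$ contributes $\lk[q]D$. On the rest we use \eqref{sep} and the fact that the total flux is zero. The contribution is
$$\lk\gamma\int|e(t)|^2|\zeta'-\zeta|\,\frac{D}{|e(t)|^2|\zeta'-\zeta|^2}\,d\zeta'\lk\gamma D .$$
This proves \eqref{self}.

Now apply \eqref{lin} to $\partial_\zeta(X-\bar x)$, whose value at $-T$ is $\lk e^{-3T}$. There are three forcing terms.
\begin{itemize}
\item The term from $u^r$ is bounded by \eqref{self}.
\item The term from $w$ is bounded by \eqref{w}, plus $K^C\varpi(1+\mathcal N)W$.
\item The term $(\nabla b(X)-\nabla b(\bar x))\bar x_\zeta$ is $\lk\gamma W$. This follows from \eqref{pos} and Lemma \ref{chord}, because $|\zeta|\omega_0\le\gamma(\omega_0+\zeta^j)$.
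\end{itemize}
Hence $\mathcal N\lk1+\gamma^{1/3}\mathcal N$. So $\mathcal N\lk1$, and \eqref{tan} follows.
\end{proof}

\begin{lem}\label{morrey}
Up to time $t^+$, the part of $q$ with $\zeta\in I'$ satisfies $[q]\lk\gamma^{3/4}$. The rest satisfies $[q]\le\gamma\beta^{-C}$.
\end{lem}

\begin{proof}
We may assume $t\ge3\Lambda$. Since its last exit from a centered ball of radius $K^{-C}$, or since time $0$ if it has not been inside, a particle has had exposure $C\log K$. It therefore suffices to estimate the length of each line in small balls within that ball.

An arc on which $|X_\zeta|\le L|e(t)|$ has length $\lk Lr$ in a ball of radius $r$, by the lower bound for chords. Note that $\omega_0e^{3\vk t'}=\gamma^{-1/4}$. By \eqref{tan}, we can take $L\lk\gamma^{-1/4}$ on $I'$. Off $I'$ we can take $L\lk\beta^{-3}$, as long as $\zeta^j\le\omega_1/\beta$.

Next let $\zeta^j\ge\omega_1/\beta$ and $|\zeta|\le\zeta_j$. This range consists of $O(T)$ dyadic intervals. If one of them meets the small ball, then by Lemma \ref{chord} and \eqref{pos} all of it has stayed in $B_{3/4}$. The error \eqref{tan} is $\lk\beta\zeta^je^{\vk t}$, so $X$ inherits the chord bound of Lemma \ref{chord}. Thus arcs are $\lk$ chords on each interval.

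It remains to treat the two outer halves of each line. Only particles that are in zone IV, or inside it, near time $0$ can come back to $B_1$. At time $-\sqrt T$ their tangents lie in the cone about $e_3$. By Proposition \ref{close}, along such a particle $\nabla u$ equals $A_\varsigma(t)$, for the level it occupies at time $0$, plus the field of zone V, plus $O(\delta_0(1+|t|))$.

The component of its unit tangent along the future expanding direction is given by the function $d$ for this perturbed path. Perturbations at time $t$ enter $d$ with a weight $e^{-c|t|}$. The component is therefore at least
$$\mu\big(1+p\cdot S_*(\zeta)\big)-C_j\delta_0-o(\mu).$$
For distant particles $S_*$ is replaced by $0$, by Lemma \ref{packet}(ii). By \eqref{Sstar} and the choice of $\mu/\delta_0$, this is at least $c_j\mu$ for $|\zeta|\ge\zeta_j$.

So at time $\sqrt T$ these arcs are graphs over $x_3$ of small slope. At time $3\Lambda$ their arcs are $\lk$ their chords, and both chords and tangents are outside the contracting cone. Afterwards both grow at the same rate $\vk$ in $B_1$.
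\end{proof}

This improves \eqref{boot}, so $t^+=t'$.

Next we locate the tube. Take the line of the marked particle, let $\zeta\in I'$, and put $Z=X(t,\zeta)-X(t,0)-y(t,\zeta)$. For $t\ge-T/2$, \eqref{ur} and \eqref{pos} give
$$\dot Z=\nabla b(t,0)Z+w(t,y)+O(K^C\gamma^{2/3}D).$$
The value of $Z$ at $-T/2$ and its jump $J$ are both $\lk e^{-3T/2}$. By \eqref{lin} and \eqref{wint}, this line is within $K^C\beta D(t')$ of the curve \eqref{target} at time $t'$. By \eqref{sep}, so is every core line.

\subsection{The velocity of the coil}
We now use only that $u\in\mathcal U$. At time $t''$, in the outer units of generation $n+1$, we have $D=\beta^{-1/2}$. For $\zeta\in I'$ the preceding estimates give:
\begin{itemize}
\item $\varphi(X_z)=\zeta/\ell+O(\gamma^{1/2})$ and $\ell|\partial_\zeta X_z|\lk1/\gamma$.
\item For $\zeta\in I$, the core is within $K^C\beta^{1/2}$ of the curve of Lemma \ref{design}.
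\item The sheath is at a distance $\gk\beta^{-1/2}$ from the origin.
\item For fixed $\zeta$, the fraction of the flux with $X_z$ in a ball of radius $r$ is $\lk r\beta^{-1/2}$ for the core, and $\lk r\beta^{1/2}$ for the sheath. This follows from \eqref{sep}, by slicing at fixed $z_1$.
\end{itemize}
Particles outside $I$ are at a distance at least $K^{C_3-C}\ge R_0$ from the origin, by the lower bound for chords. So every particle of the tube is safe or near a safe particle.

Near the part outside $I'$, the flow from $t'$ to any $t<t_*$ has Lipschitz constant $\lk e^{\vk(t''-t')}=\gamma^{-1/4}$. By Lemma \ref{morrey} and Section 2.1, this part keeps $[q]\le\gamma^{1/4}\beta^{-C}$. It is negligible by \eqref{mo}.

The same argument gives $[q]\lk e^{-3\vk(t''-t)}$ on $I'$, for $t'\le t\le t''$. The packets of generation $n+1$ have velocity gradient $\lk e^{-2\vk(t''-t)}$ at these times. Both are negligible until $t''-C\log K$.

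At later times the flow to and from $t''$ is $K^C$-Lipschitz near the vorticity. The mass of $q$ in a ball of radius $r$ is then $\lk$ the integral of the above fraction over an interval of $\varphi$. This interval has length $\lk\min(1,r+\gamma^{1/2})$. We estimate the terms of \eqref{dy} in turn.
\begin{itemize}
\item The sheath contributes $\lk\beta^{1/2}$ at every scale.
\item The core contributes $\lk\beta^{1/2}$ for $r\le\beta$.
\item The core over $I'\setminus I$ has total mass $\lk\beta^2$. It contributes $\lk\beta$ for $r\ge\beta$.
\item For $\beta\le r\le\beta^{1/8}$, the core over $I$ contributes $\lk r+\beta^{1/2}$, by Lemma \ref{design}(b).
\item For $r\le\beta^{1/8}$, the form $\tilde f\,d\varphi$ contributes $\lk r$. It is the sum of a form with vorticity $\lk1$ and a form that is itself $\lk1$.
\item For $r\ge\beta^{1/8}$, the difference between the core over $I$ and $\curl(\tilde f\,d\varphi)$ contributes $\lk\beta^{1/2}(r^{-2}+r^{-1})$. This follows from Lemma \ref{design}(c) and the straight homotopy from each core line to the curve.
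\end{itemize}
Only $O(T)$ scales matter, so the sum is $\lk\beta^{1/8}$. Taking $C_2=20$ in Lemma \ref{design} completes the proof of Proposition \ref{step}.

\subsection{Proof of Theorem \ref{main}}
At the fixed point no truncation is active. Hence $u=u[v]$, and $x_c$ is a particle trajectory. In the fixed frame, $v$ solves \eqref{tr} until $t_*$, with smooth compactly supported initial data.

On compact time intervals the flow is Lipschitz. So $q$ is bounded and $u\in C^{2,1/2}$. The flow is then $C^{2,1/2}$, hence $q\in C^{1,1/2}$, and iteration shows that the solution is smooth.

By \eqref{class}, once generation $n+1$ has started, $\|\nabla u(t)\|_\infty$ is at least the inner rate of generation $n$. These rates tend to infinity, while the starting times tend to $t_*<\infty$. \qed

\begin{rem}
The symmetry $u\mapsto\lambda u(\lambda t,x)$ shows that arbitrarily small smooth data can blow up. We make no claim about stability of the singularity. The proof uses the exact transport of $q$, and does not cover second-grade fluids with positive viscosity.
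\end{rem}

\begin{thebibliography}{JNTX}

\bibitem[ABC]{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem[A]{A} V. I. Arnold, Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits, Ann. Inst. Fourier 16 (1966).

\bibitem[BN]{BN} R. Beekie and M. Novack, Non-conservative solutions of the Euler-$\alpha$ equations, arXiv:2111.01027.

\bibitem[CG]{CG} S. Childress and A. D. Gilbert, \emph{Stretch, Twist, Fold: The Fast Dynamo}, Springer, 1995.

\bibitem[CMZ]{CMZ} D. C\'ordoba, L. Mart\'{\i}nez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, Ann. PDE 11 (2025).

\bibitem[CC]{CC} A. D. D. Craik and W. O. Criminale, Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations, Proc. Roy. Soc. London A 406 (1986).

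\bibitem[EM]{EM} D. G. Ebin and J. E. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, Ann. of Math. 92 (1970).

\bibitem[FH]{FH} B. R. Fabijonas and D. D. Holm, Mean effects of turbulence on elliptic instability in fluids, Phys. Rev. Lett. 90 (2003).

\bibitem[HMR]{HMR} D. D. Holm, J. E. Marsden and T. S. Ratiu, The Euler--Poincar\'e equations and semidirect products with applications to continuum theories, Adv. Math. 137 (1998).

\bibitem[HL]{HL} T. Y. Hou and C. Li, On global well-posedness of the Lagrangian averaged Euler equations, SIAM J. Math. Anal. 38 (2006).

\bibitem[JNTX]{JNTX} Q. Jiu, D. Niu, E. S. Titi and Z. Xin, Axisymmetric Euler-$\alpha$ equations without swirl: existence, uniqueness, and Radon measure valued solutions, arXiv:0907.2348.

\bibitem[L]{L} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, Proc. Roy. Soc. Edinburgh A 116 (1990).

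\bibitem[MRS]{MRS} J. E. Marsden, T. S. Ratiu and S. Shkoller, The geometry and analysis of the averaged Euler equations and a new diffeomorphism group, Geom. Funct. Anal. 10 (2000).

\bibitem[MS]{MS} J. E. Marsden and S. Shkoller, Global well-posedness for the Lagrangian averaged Navier--Stokes (LANS-$\alpha$) equations on bounded domains, Phil. Trans. Roy. Soc. A 359 (2001).

\bibitem[O]{O} OpenAI, Finite time blowup for the Euler equation, preprint, 2026.

\bibitem[P]{P} E. N. Parker, Hydromagnetic dynamo models, Astrophys. J. 122 (1955).

\bibitem[S]{S} S. Shkoller, Analysis on groups of diffeomorphisms of manifolds with boundary and the averaged motion of a fluid, J. Differential Geom. 55 (2000).

\bibitem[Z]{Z} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.

\end{thebibliography}

\end{document}
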